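\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\C}{{\cal C}}
\newcommand{\Q}{{\cal Q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}

\begin{document}
\title{The chromatic number of Johnson graphs\\ and optimal partitions into packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\chi(n,k,t)$ be the least number of $t$-$(n,k,1)$ packings into which all
$k$-subsets of an $n$-set can be partitioned. It is also the least number of
codes of distance at least $2(k-t+1)$ that partition the binary words of length
$n$ and weight $k$, and $\chi(n,k,k-1)$ is the chromatic number of the Johnson
graph $J(n,k)$. We determine this chromatic number for every $k$ and all
sufficiently large $n$. With $m=n-k+1$, it is $m$ if $\gcd(m,k!)=1$, it is $m+2$
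if $m$ is even and $\gcd(m+1,k!)>1$, and it is $m+1$ otherwise. We also determine
$\chi(n,k,2)$ for all large $n$, and $\chi(n,k,t)$ for every $t$ and all large
$n$ for which no inner quotient in the Johnson bound is an integer. In all these
cases the counting bound is attained, as it is in Baranyai's theorem for $t=1$.
\end{abstract}

\section{Introduction}

A $t$-$(n,k,1)$ {\it packing} is a family of $k$-subsets ({\it blocks}) of an
$n$-set $X$ in which no two blocks have $t$ common points. The largest size of
such a family is the {\it packing number} $D(n,k,t)$. In coding notation,
$D(n,k,t)=A(n,2(k-t+1),k)$. A packing that covers every $t$-subset is a
{\it Steiner system} S$(t,k,n)$. Put $U_t=1$ and
\[
U_i=\Big\lfloor\frac{n-i}{k-i}\,U_{i+1}\Big\rfloor,\qquad
r_i=(n-i)U_{i+1}-(k-i)U_i\qquad(0\le i<t).
\]
The Johnson bound \cite{Johnson} says that $D(n,k,t)\le U_0$. Caro and Yuster
\cite{CY} found $D(n,k,2)$ for large $n$, Bao and Ji \cite{BJ} finished the
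determination of $D(n,4,3)$, and Javadi, Poorhadi and Fallah \cite{JPF} studied
$D(n,k,3)$ for large $n$.

The partitioning construction for constant weight codes \cite{BSSS,BE} needs many
disjoint large packings at once. Let $\chi(n,k,t)$ be the least number of
$t$-$(n,k,1)$ packings that partition the set of all $k$-subsets of $X$. Counting
blocks gives
\begin{equation}\label{count}
\chi(n,k,t)\ge\Big\lceil \binom nk\Big/D(n,k,t)\Big\rceil .
\end{equation}
We call a partition {\it optimal} if it attains this bound. The {\it Johnson
graph} $J(n,k)$ has the $k$-subsets of $X$ as vertices, two being adjacent when
they share $k-1$ points. Thus $\chi(J(n,k))=\chi(n,k,k-1)$.

Finding $\chi(J(n,k))$ is a long-standing problem; see \cite{BSSS,EB,BE} and
\cite[Chapter 16]{GM}. The value is at least $n-k+1$. Graham and Sloane \cite{GS}
showed that it is at most $n$, and Etzion and Bitan \cite{EB} improved this for
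special parameters. The case $k=3$ was settled through the work of Lu \cite{Lu},
Teirlinck \cite{Teirlinck}, Etzion \cite{Etzion} and Ji \cite{Ji}. For general
$k$, Baranyai \cite{Baranyai} solved the case $t=1$, the theorem of Pippenger and
Spencer \cite{PS} gives $\chi(n,k,t)=(1+o(1))\binom{n-t}{k-t}$, and Keevash
\cite{K2} proved the existence of large sets of Steiner systems. The next theorem
collects the exact results among these.

\begin{theorem}\label{known}{\rm\cite{Baranyai,Etzion,GS,Ji,K2,Lu,Teirlinck}}
Equality holds in $(\ref{count})$ if $t=1$; if $(k,t)=(3,2)$ and $n>7$; and if $n$
is sufficiently large and $\binom{k-i}{t-i}$ divides $\binom{n-i}{t-i}$ for
$0\le i<t$.
\end{theorem}

When $k$ is large, few orders satisfy these divisibility conditions, and deleting
points from a large set of the next such order may give nothing better than the
Graham--Sloane bound. Our aim is to treat the other orders. We prove that for
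every $k\ge3$ and all $n\ge n_0(k)$, with $m=n-k+1$,
\begin{equation}\label{formula}
\chi(J(n,k))=\left\{
\begin{array}{ll}
m & \mbox{if } \gcd(m,k!)=1,\\
m+2 & \mbox{if $m$ is even and } \gcd(m+1,k!)>1,\\
m+1 & \mbox{otherwise.}
\end{array}\right.
\end{equation}
For example, for large $n$ the number of $3$-$(n,4,1)$ packings needed to
partition all quadruples is $n-3$ if $n\equiv2,4\pmod 6$, is $n-2$ if
$n\equiv0,1,3\pmod6$, and is $n-1$ if $n\equiv5\pmod6$. The partitions behind
(\ref{formula}) are optimal, and we can show this without knowing $D(n,k,k-1)$.
We also construct optimal partitions for $t=2$ and all large $n$, and for
arbitrary $t$ and all large $n$ with $r_1\cdots r_{t-1}\ne0$. For fixed $t$, the
density of these last orders tends to $1$ as $k$ grows. We give no explicit
$n_0(k)$, and we do not decide whether (\ref{count}) is sharp in the remaining
cases.

The plan of first choosing the uncovered $t$-sets and then decomposing their
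complement was used for a single packing in \cite{CY,JPF}. Here the uncovered
sets of all the packings have to be chosen together, and this is the main work.
The decomposition theorems that we apply are due to Keevash \cite{K1,K2,K3} and
to Glock, K\"uhn, Lo and Osthus \cite{GKLO}.

Section 2 gives direct constructions of the uncovered sets for $t=k-1$ and for
$t=2$. Section 3 turns such data into a partition, and gives a recursive
construction that raises the strength by one. Section 4 combines these tools and
ends with the main theorem.

\section{Small leaves}

Throughout, $k>t\ge2$ are fixed, $n\to\infty$, and
\[
s=k-t,\qquad \Lambda=\binom{n-t}{s}.
\]
All conclusions are for sufficiently large $n$. Estimates written with $O$, $o$
and $\Omega$ are uniform over the sets and indices concerned. An event holds
{\it whp} if it fails with probability $\exp(-n^{\Omega(1)})$, so polynomially
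many such events hold together whp. We use the Chernoff bound for sums of
independent bounded variables, for hypergeometric variables, and for sums of
indicators whose conditional probabilities, given the past, have deterministic
upper bounds.

A {\it signed $i$-graph} is an integer-valued function $G$ on the $i$-subsets of
$X$. It is an {\it $i$-multigraph} if its values are non-negative, and an
{\it $i$-graph} if they are $0$ or $1$. In these cases we identify $G$ with its
multiset of edges. The complete $i$-graph on $X$ is $K^i$. Put
$\deg_G(S)=\sum_{E\supseteq S}G(E)$ and $|G|=\deg_G(\emptyset)$. For an
$i$-multigraph, $\Delta(G)$ is the largest degree of an $(i-1)$-set. For $j\le i$
let $\partial_jG$ be the signed $j$-graph $S\mapsto\deg_G(S)$. Then
\begin{equation}\label{deg}
\deg_{\partial_jG}(S)=\binom{i-l}{j-l}\deg_G(S)\qquad(|S|=l\le j).
\end{equation}
A signed $b$-graph $G$ is {\it $q$-divisible} if $\binom{q-l}{b-l}$ divides the
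degree of every $l$-set, for $0\le l\le b$. By (\ref{deg}), $\partial_b\B$ is
$q$-divisible for every signed $q$-graph $\B$. A {\it $q$-decomposition} of $G$
is a $q$-multigraph $\B$ with $\partial_b\B=G$.

A {\it neighbour} of a $(b-1)$-set $R$ in a $b$-graph is a point $v$ such that
$R\cup\{v\}$ is an edge. For fixed $0<p\le1$, a $b$-graph on $X$ is
{\it $p$-typical} if, for every fixed $l$, any $l$ distinct $(b-1)$-sets have
$(p^l+o(1))n$ common neighbours. Deleting a subgraph $\Gamma$ with
$\Delta(\Gamma)=o(n)$ preserves this property. The following result is
\cite[Theorems 1.1 and 1.2]{GKLO}; the last sentence of (i) was first proved in
\cite{K1}.

\begin{theorem}\label{decomp}{\rm\cite{GKLO,K1}}
Let $W$ be a fixed non-empty $b$-graph on more than $b$ vertices, and let $G$ be
a $p$-typical $b$-graph.

{\rm(i)} Suppose that for each $l<b$ the greatest common divisor of the degrees
of the $l$-sets in $W$ divides the degree of every $l$-set in $G$. Then $G$ is an
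edge-disjoint union of copies of $W$. In particular, for fixed $q>b$, if $G$ is
$q$-divisible then it has a $q$-decomposition.

{\rm(ii)} There are edge-disjoint copies of $W$ in $G$ such that the $b$-graph
$L$ of uncovered edges has $\Delta(L)\le C$, where $C$ depends only on $W$ and
$p$.
\end{theorem}

A {\it small leave} is a $t$-graph $L$ such that $\Delta(L)=o(n)$ and $K^t-L$ is
$k$-divisible. By Theorem \ref{decomp}, it is the set of $t$-sets left uncovered
by some packing. We say that small leaves $L_1,\ldots,L_N$ {\it fit} a $k$-graph
$F$ if there is a $k$-multigraph $Z$ such that
\begin{equation}\label{fit}
\sum_{c=1}^N(K^t-L_c)=\partial_t(F+Z).
\end{equation}
The indices $c$ are called {\it colours}. Note that $\partial_tK^k=\Lambda K^t$.

A {\it gadget} is a $b$-graph together with a $b$-set of its vertices, the
{\it root}, which is not an edge. The next lemma is a random greedy argument of
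the kind used in \cite{GKLO,K1}.

\begin{lemma}\label{greedy}
Let $G$ be a $p$-typical $b$-graph and let $e$ be a $b$-multigraph with
$\Delta(e)=o(n)$. To each edge $E$ of $e$, counted with multiplicity, assign a
gadget from a fixed finite list. There is a random procedure which whp embeds
these gadgets edge-disjointly in $G$, each with its root on the corresponding
$E$, so that their union $\Gamma$ has $\Delta(\Gamma)=o(n)$. Given the earlier
embeddings, a specified non-root vertex goes to a specified point with
probability $O(1/n)$.
\end{lemma}

\begin{proof}
Choose $\gamma=o(1)$ with $\gamma\ge n^{-1/2}$ and $\Delta(e)\le\gamma n$. Embed
the gadgets in turn, each uniformly among the embeddings that avoid the union
$\Gamma$ of the earlier ones. Stop if $\Delta(\Gamma)>\sqrt\gamma\,n$. Until then
$G-\Gamma$ is $p$-typical, so there are $\Omega(n)$ choices for each non-root
vertex when these are placed one at a time. Hence $j$ specified non-root vertices
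go to $j$ specified points with probability $O(n^{-j})$.

Fix a $(b-1)$-set $R$. For $0\le j<b$ there are $O(\gamma n^{j+1})$ edges $E$ of
$e$ with $|R\setminus E|=j$. The gadget at such an edge contains all points of
$R$ with conditional probability $O(n^{-j})$. By the Chernoff bound, whp every
$R$ has $\deg_\Gamma(R)=O(\gamma n)$, and then the procedure does not stop early.
\end{proof}

If every gadget consists of all $b$-subsets of a $(b+1)$-set other than the root,
we say that we {\it cover $e$ in $G$}. The $(b+1)$-sets used form a multigraph
$y$ with $\partial_by=e+\Gamma$.

\begin{lemma}\label{signed}
Let $k=t+1$ and let $m=n-t$ be odd. There are $t$-multigraphs $z^+,z^-$ such that
$K^t-z^++z^-$ is $k$-divisible, $|z^++z^-|=o(n^{t-1})$ and
$\Delta(z^++z^-)=O(1)$.
\end{lemma}

\begin{proof}
By Theorem \ref{decomp}(ii) there is a $(t-1)$-graph $L$ with $\Delta(L)=O(1)$
such that $K^{t-1}-L$ is $k$-divisible. Put $\beta=(m+1)/2$, and let $\beta_0$ be
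its remainder modulo $k!$. Then
\[
w=\beta K^{t-1}-\beta_0L=\beta(K^{t-1}-L)+(\beta-\beta_0)L
\]
is $k$-divisible. So for $l\le t-1$ the degree of an $l$-set in $2w$ is a
multiple of $2\binom{k-l}{t-1-l}=(k-l)(t-l)$. It follows that the multigraph
\[
g=2\beta_0L=\partial_{t-1}K^t-2w
\]
is $t$-divisible.

Fix $0<p<1$. A random $(t-1)$-graph of density $p$ is whp $p$-typical. By
Theorem \ref{decomp}(ii) it has a $p$-typical subgraph $G$ with a
$t$-decomposition $z^-$. Cover $g$ in $G$, obtaining $y$ with
$\partial_{t-1}y=g+\Gamma$. The graph $G-\Gamma=G+g-\partial_{t-1}y$ is
$p$-typical and $t$-divisible, so it has a $t$-decomposition $y'$. Put
$z^+=y+y'$. Then
\[
\partial_{t-1}(K^t-z^++z^-)=2w,\qquad \partial_{t-1}(z^++z^-)=2G+g.
\]
By the first identity and (\ref{deg}), for $l\le t-1$ the degree of an $l$-set in
$K^t-z^++z^-$ is a multiple of $k-l=\binom{k-l}{t-l}$. By the second,
$\Delta(z^++z^-)\le2+2\,k!$ and $|z^++z^-|\le(2p+o(1))n^{t-1}$. As $p$ is
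arbitrary, we may let it tend to $0$ sufficiently slowly.
\end{proof}

\begin{lemma}\label{leaves1}
Let $k=t+1$ and let $m=n-t$ be odd. There are $m+1$ small leaves that fit $K^k$.
\end{lemma}

\begin{proof}
For signed $t$-graphs write $G\equiv G'$ if $G-G'$ is $k$-divisible. For
$1\le c\le m+1$, let $(z_c^+,z_c^-)$ be the images of the pair in Lemma
\ref{signed} under independent uniformly random permutations of $X$. Then
$z_c^+-z_c^-\equiv K^t$. In $e=\sum_c(z_c^++z_c^-)$, the degree of a $(t-1)$-set
is a sum of $m+1$ independent bounded variables, each of mean $o(1)$. So we may
assume that $\Delta(e)=o(n)$.

We use two gadgets with root $E_0$. Let $W^-$ consist of the $t$-subsets other
than $E_0$ of a $k$-set containing $E_0$. Obtain $W^+$ from $W^-$ by replacing
each edge $E$ with the other $t$-subsets of $E\cup\{v_E\}$, where the $v_E$ are
distinct new vertices. Regarding $E_0$ as a $t$-graph with one edge, we have
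$W^-\equiv-E_0$ and $W^+\equiv-W^-\equiv E_0$.

Apply Lemma \ref{greedy} to $e$ in $K^t$, assigning $W^+$ to the edges of each
$z_c^+$ and $W^-$ to those of each $z_c^-$. Let $L_c$ be the union of the gadgets
belonging to $c$. The $L_c$ are pairwise disjoint $t$-graphs,
$\Delta(\sum_cL_c)=o(n)$, and $L_c\equiv z_c^+-z_c^-\equiv K^t$. Thus they are
small leaves. The $t$-graph $K^t-\sum_cL_c$ is $1$-typical, and
\[
K^t-\sum_cL_c\equiv-mK^t=-\partial_tK^k\equiv0 .
\]
It therefore has a $k$-decomposition $Z$, and (\ref{fit}) holds with $F=K^k$.
\end{proof}

\begin{lemma}\label{leaves2}
Let $t=2$, $k\ge4$ and $r_1=0<r_0$. There are
$N=\lceil\binom nk/(U_0-1)\rceil$ small leaves that fit $K^k$.
\end{lemma}

\begin{proof}
We may regard $r_0$ as fixed. Since $n(n-1)=(k-1)(kU_0+r_0)$, the number
$(k-1)(k+r_0)$ is even, and there is a $(k-1)$-regular graph $W$ on $k+r_0$
vertices. We have $\binom n2-|W|=(U_0-1)\binom k2$, and $k-1$ divides $n-1$. So
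every copy of $W$ is a small leave. Put $\mu=N-\Lambda$ and
$\sigma=N(U_0-1)-\binom nk$. Then $0\le\sigma<U_0$ and
\begin{equation}\label{edges}
\mu\binom n2=N|W|+\sigma\binom k2 .
\end{equation}
As $N\ge\Lambda\ge\binom{n-2}2$ and $|W|>7$, we have $\mu\ge3$. It suffices to
split $\mu K^2$ into $N$ copies of $W$ and $\sigma$ cliques of order $k$, for
these cliques can serve as $Z$.

By Theorem \ref{decomp}(i), some fixed complete graph $K_v$ can be split both
into $k$-cliques and into copies of $W$. Regard $\mu K^2$ as $\mu$ layers, each
equal to $K^2$. Use Theorem \ref{decomp}(ii) to pack the first two layers with
copies of $K_v$. Split just enough of these copies into $k$-cliques to supply
$\sigma$ cliques, and split the others into copies of $W$. The uncovered edges,
together with the $O(1)$ surplus cliques, form a multigraph $e$ with
$\Delta(e)=O(1)$.

In each further layer, first apply Lemma \ref{greedy} to extend every edge of $e$
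to a copy of $W$. The rest of the layer is $1$-typical. Unless this is the last
layer, pack the rest with copies of $W$ by Theorem \ref{decomp}(ii), and let $e$
now denote the uncovered graph. The bound on $\Delta(e)$ is the same for all
these layers. In the last layer, the rest has all degrees divisible by $k-1$, and
its size is divisible by $|W|$ by (\ref{edges}). Theorem \ref{decomp}(i) splits
it into copies of $W$. By (\ref{edges}), we have used $N$ copies of $W$ in all.
\end{proof}

\section{Constructions for partitions}

We begin with Keevash's theorem on partite decompositions. Let $H$ be a fixed
$\rho$-graph on $q$ vertices, with its vertex set divided into parts $P_j$. Let
$H^*$ be a $\rho$-graph with corresponding parts $P_j^*$. The {\it index} of a
set of vertices is the list of the sizes of its intersections with the parts. Let
$I$ be the set of indices of the edges of $H$, and assume that every edge of
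$H^*$ has its index in $I$. The {\it degree vector} of a set records, for each
$\iota\in I$, the number of edges of index $\iota$ containing it. Consider the
following properties.

\medskip
(K1) The sizes $|P_j^*|$ tend to infinity, and any two of them are within a
factor $4q$ of each other.

(K2) The degree vector of any set in $H^*$ is an integer combination of the
degree vectors in $H$ of sets with the same index.

(K3) There are fixed numbers $d_\iota$, positive for $\iota\in I$ and zero
otherwise, such that for every fixed $l$ and every $j$, any $l$ distinct
$(\rho-1)$-sets $f_1,\ldots,f_l$ have
$(1+o(1))|P_j^*|\,d_{\iota_1}\cdots d_{\iota_l}$ common neighbours in $P_j^*$.
Here $\iota_i$ is the index of $f_i$ with its $j$th entry increased by one.

\medskip
\noindent
The next statement is the constant density case of \cite[Theorem 3.2]{K3}, which
is derived from \cite[Theorem 7.8]{K2}.

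\begin{theorem}\label{partite}{\rm\cite{K2,K3}}
If {\rm(K1)--(K3)} hold, then $H^*$ is an edge-disjoint union of copies of $H$,
in each of which every $P_j$ is mapped into $P_j^*$.
\end{theorem}

Call a family $G_1,\ldots,G_N$ of $b$-graphs on $X$ {\it jointly $p$-typical} if
the following hold for every fixed $l$.

\medskip
(T1) For any $l$ distinct pairs $(c_i,R_i)$ of a colour and a $(b-1)$-set, there
are $(p^l+o(1))n$ points $v$ such that $R_i\cup\{v\}\in G_{c_i}$ for all $i$.

(T2) Any $l$ distinct $b$-sets lie together in $(p^l+o(1))N$ of the $G_c$.

\medskip
\noindent
The proof of the next lemma adapts the encoding of large sets in \cite{K2}. We
add a part that accounts for large multiplicities.

\begin{lemma}\label{simult}
Fix $a>b\ge1$ and $u\ge0$ with $a+u=b+s$. Let $N=n_1\cdots n_s$, where the $n_j$
are integers between $n/(2s)$ and $2n$. Let $G_1,\ldots,G_N$ be jointly
$p$-typical $a$-divisible $b$-graphs, and let $F$ be an $a$-multigraph with
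$\partial_bF=\sum_cG_c$. Suppose that either

{\rm(i)} $u=0$, and $F$ is an $a$-graph with $\Delta(K^a-F)=o(n)$; or

{\rm(ii)} $u\ge1$, and $F(A)=(d+o(1))\binom nu$ for all $a$-sets $A$, where
$0<d<1$ is fixed.

\noindent
Then $F=\sum_c\B_c$, where $\B_c$ is an $a$-decomposition of $G_c$.
\end{lemma}

\begin{proof}
The parts of $H^*$ are $X,Y_0,Y_1,\ldots,Y_s$, where $|Y_0|=n$ and $|Y_j|=n_j$
for $j\ge1$. Take a uniformly random bijection $c\mapsto B_c$ from the colours to
the transversals of $Y_1,\ldots,Y_s$. Independently for each $a$-set
$A\subseteq X$, order the $u$-subsets of $Y_0$ at random, and let $\C_A$ consist
of the first $F(A)$ of them. The edges of $H^*$ are
\[
A\cup C\quad(C\in\C_A),\qquad S\cup B_c\quad(S\in G_c).
\]
The parts of $H$ are an $a$-set $A_0$, a $u$-set $C_0$ and singletons
$\{y_1\},\ldots,\{y_s\}$. Its edges are $A_0\cup C_0$ and the sets
$S\cup\{y_1,\ldots,y_s\}$, where $S$ is a $b$-subset of $A_0$. In case (i) we
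omit the parts $Y_0$ and $C_0$, and put $d=1$. Property (K1) is clear.

To check (K2), it is enough to consider a set $f$ contained in an edge of $H^*$.
Put $l=|f\cap X|$, and read $\binom{a-l}{b-l}$ as $0$ if $l>b$. If
$f\subseteq X$, then by (\ref{deg}) its degree vector is $\deg_F(f)$ times
$(1,\binom{a-l}{b-l})$. If $f$ meets $Y_0$, its degree vector is a multiple of
$(1,0)$. If $f$ meets $Y_1\cup\cdots\cup Y_s$, its degree vector is a multiple of
$(0,\binom{a-l}{b-l})$, because every $G_c$ is $a$-divisible. In each case the
vector named is the degree vector in $H$ of a set with the same index as $f$.

We check (K3) with densities $d$ and $p$ for the two kinds of edges. If some
$\iota_i\notin I$, there are no common neighbours, as required. Otherwise there
are three cases.

In $X$, the given sets have the form $R\cup B_c$ or $R'\cup C$. By (T1), those of
the first form have the required number of common neighbours. If there are $l'$
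sets of the second form, the proportion of these points that are also their
common neighbours has mean $d^{\,l'}+o(1)$. In case (i) this proportion is always
$1-o(1)$.

In $Y_0$, the number of common neighbours of $l$ sets has mean $(d^{\,l}+o(1))n$.

In $Y_j$ with $j\ge1$, the given sets have the form $S_i\cup B_i'$, where $B_i'$
is a transversal with its $j$th vertex missing. A vertex of $Y_j$ completes the
different $B_i'$ to the labels of colours sampled uniformly without replacement.
By (T2), the number of common neighbours has mean $(p^l+o(1))n_j$.

Each count is determined by the values of our random bijections and orderings at
$O(n)$ specified places, and a transposition changes it by $O(1)$. By Azuma's
inequality it is whp within $n^{2/3}$ of its mean. So we may assume (K3).

Apply Theorem \ref{partite}, and let $\B_c$ consist of the images of $A_0$ in
those copies of $H$ that contain $B_c$. Then $\partial_b\B_c=G_c$, and each
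$a$-set $A$ is used $|\C_A|=F(A)$ times in all.
\end{proof}

\begin{construction}\label{C1}
Let $F$ be a $k$-graph with $\Delta(K^k-F)=o(n)$, and let $N=(1+o(1))\Lambda$. If
small leaves $L_1,\ldots,L_N$ fit $F$, then $F$ can be partitioned into $N$
$t$-$(n,k,1)$ packings. If $Z=0$ in $(\ref{fit})$, the $c$th packing can be taken
to be a $k$-decomposition of $K^t-L_c$.
\end{construction}

\begin{proof}
For every $t$-set $T$, equation (\ref{fit}) gives
\begin{equation}\label{load}
\deg_Z(T)+\sum_cL_c(T)=N-\deg_F(T)=o(n^s).
\end{equation}

{\it Step 1.} We can make $Z=0$ while changing only leaves with $c>N/2$. Take the
blocks of $Z$ in turn. For each, choose a uniformly random colour $c>N/2$ whose
current leave contains no $t$-subset of the block, and add all these $t$-subsets
to $L_c$. By (\ref{load}), at least $N/3$ colours are always available. A
$(t-1)$-set lies in $o(n^{s+1})$ blocks of $Z$, and each goes to a given colour
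with conditional probability $O(n^{-s})$. So whp all the enlarged leaves have
$\Delta=o(n)$. They are small leaves, and they satisfy (\ref{fit}) with $Z=0$.

{\it Step 2.} Suppose that $Z=0$ and that $N$ is an $s$th power. The graphs
$K^t-L_c$ are jointly $1$-typical, with (T2) following from (\ref{load}). Also
$N^{1/s}=(1+o(1))n/(s!)^{1/s}$. Lemma \ref{simult}(i), with $a=k$ and $b=t$,
gives the partition.

{\it Step 3.} Suppose that $Z=0$ and $N_0<N<N_1$, where $N_0,N_1$ are consecutive
$s$th powers. Then $N_1-N_0=O(n^{s-1})$. Let $\Q$ be a $k$-decomposition of
$K^t-L_1$. Append $N_1-N$ new colours, each with leave $L_1$. The enlarged family
fits $F$, with $(N_1-N)\Q$ in the role of $Z$. Applying Steps 1 and 2 to it, we
obtain in particular pairwise disjoint $k$-decompositions $\B_c\subseteq F$ of
the unchanged graphs $K^t-L_c$, for $c\le N/2$.

Choose $N-N_0$ of these colours uniformly at random, and let $F'$ be the union of
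their packings. A $(k-1)$-set lies in fewer than $n$ blocks of $F$, and in at
most one block of each packing. Its degree in $F'$ is thus hypergeometric with
mean $O(1)$, so we may assume that $\Delta(F')=o(n)$. The other $N_0$ leaves of
the family $L_1,\ldots,L_N$ fit $F-F'$ with $Z=0$. Step 2 completes the
partition.
\end{proof}

The second construction passes from $b$-graphs to $(b+1)$-graphs. It prescribes
both the degrees in each colour and the total multiplicity of each edge. It must
also avoid repeated edges within a colour, since a leave cannot have any.

\begin{construction}\label{C2}
Let $s\ge2$ and $N=(1+o(1))\Lambda$, and fix integers $b,r\ge1$. For
$1\le c\le N$ let $g_c=rK^b+h_c$ be $(b+1)$-divisible, where the $h_c$ are
$b$-multigraphs with $\Delta(h_c)=O(1)$ and $\sum_ch_c(S)=O(N/n)$ for all
$b$-sets $S$. Let $M$ be a $(b+1)$-multigraph with $\partial_bM=\sum_cg_c$, all
of whose values are $(r+o(1))N/n$. Then there are $(b+1)$-graphs $x_c$ with
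$\partial_bx_c=g_c$ and $\sum_cx_c=M$.
\end{construction}

\begin{proof}
Note that $N/n=\Omega(n)$. Each $x_c$ is made of three parts.

{\it The first part.} By Theorem \ref{decomp}(ii) there is a $b$-$(n,b+r,1)$
packing $\Q$ whose uncovered $b$-graph $L$ has $\Delta(L)=O(1)$. Let $(\Q_c,L_c)$
be the images of $(\Q,L)$ under independent uniformly random permutations of $X$.
In each block of each $\Q_c$, independently mark one uniformly random
$(b+1)$-subset. Let $y_c$ be the $(b+1)$-graph of unmarked $(b+1)$-subsets of
blocks of $\Q_c$, and let $G_c$ consist of the $b$-subsets of the marked sets.
Since $\partial_by_c=r(K^b-L_c)-G_c$, we have
\[
g_c-\partial_by_c=G_c+e_c,\qquad\mbox{where } e_c=h_c+rL_c,\quad
\Delta(e_c)=O(1).
\]
An edge of $y_c$ has at most one $b$-subset in $G_c$.

A $b$-subset of a block belongs to $G_c$ with probability
$p=r/\binom{b+r}{b+1}$. We claim that whp the $G_c$ are jointly $p$-typical. For
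(T1), condition on the $\Q_c$. Two distinct $(b-1)$-sets lie together in at most
one block of $\Q_c$. Hence, for all but $O(1)$ points $v$, the sets
$R_i\cup\{v\}$ are $b$-sets lying in blocks of the $\Q_{c_i}$, and these blocks
are marked independently of each other. The count in (T1) therefore has mean
$(p^l+o(1))n$. It depends on $O(n)$ markings, each of which affects it by $O(1)$,
so Azuma's inequality applies. For (T2), any $l$ distinct $b$-sets lie in $l$
distinct blocks of $\Q_c$ with probability $1-O(1/n)$. So they all belong to
$G_c$ with probability $p^l+o(1)$, independently for different $c$, and the
Chernoff bound applies.

A given $b$-set belongs to $L_c$ with probability $O(1/n)$. A given $(b+1)$-set
belongs to $y_c$ with probability $|y_c|/\binom n{b+1}=(r-p+o(1))/n$. We may thus
fix an outcome in which the $G_c$ are jointly $p$-typical and, for all $b$-sets
$S$ and $(b+1)$-sets $A$,
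\begin{equation}\label{loads}
\sum_ce_c(S)=O(N/n),\qquad \sum_cy_c(A)=(r-p+o(1))N/n.
\end{equation}

{\it The second part.} For each $c$ in turn, cover $e_c$ in $G_c$ by Lemma
\ref{greedy}. This gives $y_c'$ with $\partial_by_c'=e_c+\Gamma_c$, where
$\Gamma_c\subseteq G_c$ and $\Delta(\Gamma_c)=o(n)$. When $b=1$, we do not allow
$\Gamma_c$ to use the $O(1)$ points in those blocks of $\Q_c$ that contain an
edge of $e_c$.

Then $y_c+y_c'$ has no repeated edge. For $b=1$ this follows from the restriction
just made. For $b\ge2$, an edge of $y_c'$ has at least two $b$-subsets in $G_c$,
so it is not in $y_c$; and two equal edges of $y_c'$ would have a $b$-subset that
is the root of neither, although the gadgets are edge-disjoint.

By (\ref{loads}), a $(b+1)$-set $A$ contains $O(N/n)$ roots, counted over all
colours. Each is extended to $A$ with conditional probability $O(1/n)$. So we may
assume that $\sum_cy_c'(A)=o(N/n)$ for all $A$. Every $b$-set then belongs to
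$o(N)$ of the $\Gamma_c$. It follows that the $(b+1)$-divisible graphs
\[
G_c'=G_c-\Gamma_c=g_c-\partial_b(y_c+y_c')
\]
are jointly $p$-typical.

{\it The third part.} Put $\nu=\lfloor N^{1/s}\rfloor$, $\xi=N/\nu^{s-2}$,
$\alpha=\lceil\sqrt\xi\,\rceil$ and $\beta=\lceil\sqrt{\alpha^2-\xi}\,\rceil$.
Then $\beta=O(\sqrt n)$ and $0\le\xi-(\alpha^2-\beta^2)\le2\beta$. So the product
$N_0=(\alpha+\beta)(\alpha-\beta)\nu^{s-2}$ has the form required in Lemma
\ref{simult}, and
\[
0\le N-N_0=O(n^{s-3/2})=o(N/n).
\]
For $c>N_0$ take any $(b+1)$-decomposition $\B_c$ of $G_c'$, using Theorem
\ref{decomp}. Put
\[
F=M-\sum_{c\le N}(y_c+y_c')-\sum_{c>N_0}\B_c .
\]
Then $\partial_bF=\sum_{c\le N_0}G_c'$, and every value of $F$ is
$(p+o(1))N/n=(p/s+o(1))\binom n{s-1}$. Lemma \ref{simult}(ii), with $a=b+1$ and
$u=s-1$, splits $F$ into $(b+1)$-decompositions $\B_c$ of the $G_c'$ with
$c\le N_0$.

Let $x_c=y_c+y_c'+\B_c$. Then $\partial_bx_c=g_c$ and $\sum_cx_c=M$. The edges of
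$\B_c$ are distinct and have all their $b$-subsets in $G_c'$. No edge of $y_c$ or
$y_c'$ has this last property, so $x_c$ has no repeated edge.
\end{proof}

\section{Existence of optimal partitions}

We first deal with the Johnson graphs.

\begin{lemma}\label{johnson}
Let $t=k-1$. Then $(\ref{formula})$ holds, and there is equality in
$(\ref{count})$.
\end{lemma}

\begin{proof}
Here $\Lambda=m$. The graph $K^t$ is $k$-divisible exactly when $j$ divides
$\binom{m+j-1}{j-1}$ for $2\le j\le k$. This holds if $\gcd(m,k!)=1$, since
$m\binom{m+j-1}{j-1}=j\binom{m+j-1}{j}$. It fails if a prime $j\le k$ divides
$m$, since then $\binom{m+j-1}{j-1}\equiv1\pmod j$. So $K^t$ is $k$-divisible if
and only if $\gcd(m,k!)=1$.

Write $D=D(n,k,t)$. Counting $t$-sets gives $\binom nk/D\ge m$. Equality requires
an S$(t,k,n)$, and hence $\gcd(m,k!)=1$. Now let $m$ be even. There are $m+1$
points outside a $(t-1)$-set, so it lies in at most $m/2$ blocks of a packing.
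Therefore
\[
D\le\frac m2\binom n{k-2}\Big/\binom k2=\binom nk\Big/(m+1).
\]
If equality holds, every $(t-1)$-set lies in exactly one uncovered $t$-set.
Adjoining one new point to all uncovered $t$-sets then gives an S$(t,k,n+1)$, so
$\gcd(m+1,k!)=1$. Thus in all cases the right side of (\ref{count}) is at least
the right side of (\ref{formula}).

It remains to construct the partitions. If $\gcd(m,k!)=1$, use Theorem
\ref{known}. For every odd $m$, Lemma \ref{leaves1} and Construction \ref{C1}
give $\chi(J(n,k))\le m+1$. If $m$ is even, apply these two cases to $J(n+1,k)$,
which contains $J(n,k)$. They give $m+1$ colours if $\gcd(m+1,k!)=1$, and $m+2$
colours otherwise.
\end{proof}

For $s\ge2$ we shall need two rounding facts. The first is elementary. If
integers $d_v$ $(v\in X)$ satisfy $0\le d_v\le N$ and $\sum_vd_v=jN$, then there
are $N$ subsets of $X$ of size $j$, not necessarily distinct, with $v$ in exactly
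$d_v$ of them. Indeed, list each $v$ in $d_v$ consecutive places, and {\it deal}
the list cyclically into $N$ sets. The second is the theorem of Beck and Fiala.

\begin{theorem}\label{BF}{\rm\cite{BF}}
Suppose that each element of a finite set has a weight in $[0,1]$ and lies in at
most $C$ members of a given family of subsets. Then the weights can be rounded to
$0$ or $1$ so that the total weight of each member changes by at most $C$.
\end{theorem}

Call a $k$-multigraph {\it balanced} if, for each $i\le t$, the degrees of any
two $i$-sets differ by $O(1)$.

\begin{lemma}\label{balanced}
For $0\le\sigma\le\binom nk$ there is a balanced $k$-multigraph with $\sigma$
edges in which the degrees of any two points differ by at most one.
\end{lemma}

\begin{proof}
Choose integers $d_v$ that differ by at most one and have sum $k\sigma$. If
$\sigma\le2^kn$, they are bounded, and dealing into $\sigma$ sets gives the
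result. Otherwise give every $k$-set the weight $(\sigma-2^kn)/\binom nk$. A
$k$-set has $2^k$ subsets, so Theorem \ref{BF} rounds these weights to a
$k$-graph $Z_0$ while changing every degree, including that of $\emptyset$, by at
most $2^k$. The numbers $d_v-\deg_{Z_0}(v)$ are within $2^k+1$ of $k2^k$, and so
are non-negative and bounded. Their sum is $k(\sigma-|Z_0|)$, where
$\sigma-|Z_0|\ge2^k(n-1)$. Deal them into $\sigma-|Z_0|$ sets, and add these sets
to $Z_0$.
\end{proof}

\begin{lemma}\label{leaves3}
Let $s\ge2$, $r_1\cdots r_{t-1}\ne0$ and $N=(1+o(1))\Lambda$. Let $\A$ be a
balanced $k$-multigraph with $NU_0$ edges, in which every point has degree at
most $NU_1$. Then there are small leaves $L_1,\ldots,L_N$ with
$\sum_c(K^t-L_c)=\partial_t\A$. Moreover, every $k$-decomposition of each
$K^t-L_c$ is balanced and has $U_0$ blocks.
\end{lemma}

\begin{proof}
We may regard the $r_i$ as fixed. Put $M_i=NU_iK^i-\partial_i\A$ for
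$0\le i\le t$. Then $M_0=0$ and, by (\ref{deg}),
\begin{equation}\label{M}
\partial_iM_{i+1}=Nr_iK^i+(k-i)M_i\qquad(0\le i<t).
\end{equation}
Induction on $i$ shows that the mean value of $M_{i+1}$ is $(r_i+o(1))N/n$. As
$\A$ is balanced and $N/n\to\infty$, this estimate holds for every value. In
particular $M_2,\ldots,M_t$ are multigraphs. So is $M_1$, by hypothesis.

We construct $i$-graphs $x_{c,i}$ with $\sum_cx_{c,i}=M_i$, starting from
$x_{c,0}=0$, such that
\begin{equation}\label{x}
\partial_ix_{c,i+1}=r_iK^i+(k-i)x_{c,i}\qquad(0\le i<t).
\end{equation}
This equation implies $\Delta(x_{c,i+1})\le2k$. To obtain the $x_{c,1}$, deal
$M_1$ into $N$ sets of size $r_0$.

Suppose that $x_{c,0},\ldots,x_{c,i}$ have been found, where $1\le i\le t$. Put
$w_{c,j}=U_jK^j-x_{c,j}$. Equation (\ref{x}) says that
$\partial_jw_{c,j+1}=(k-j)w_{c,j}$ for $j<i$. By (\ref{deg}) and induction,
\begin{equation}\label{w}
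\deg_{w_{c,i}}(S)=\binom{k-l}{i-l}w_{c,l}(S)\qquad(|S|=l\le i).
\end{equation}
If $i<t$, consider
\[
g_c=r_iK^i+(k-i)x_{c,i}=U_{i+1}\,\partial_iK^{i+1}-(k-i)w_{c,i}.
\]
Since $(k-i)\binom{k-l}{i-l}=(i+1-l)\binom{k-l}{i+1-l}$, equation (\ref{w}) shows
that $g_c$ is $(i+1)$-divisible. By (\ref{M}), $\sum_cg_c=\partial_iM_{i+1}$.
Construction \ref{C2}, with $b=i$, $r=r_i$, $h_c=(k-i)x_{c,i}$ and $M=M_{i+1}$,
now gives the $x_{c,i+1}$.

Finally let $L_c=x_{c,t}$. Then $K^t-L_c=w_{c,t}$ is $k$-divisible by (\ref{w}),
and $\sum_c(K^t-L_c)=NK^t-M_t=\partial_t\A$. By (\ref{deg}) and (\ref{w}), an
$l$-set $S$ lies in exactly $U_l-x_{c,l}(S)$ blocks of any $k$-decomposition of
$K^t-L_c$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{generic}
Let $s\ge2$ and $r_1\cdots r_{t-1}\ne0$. Then $K^k$ has an optimal partition into
$N=\lceil\binom nk/U_0\rceil$ packings. If also $r_0\ne0$, we can require that
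$N-1$ of them have $U_0$ blocks.
\end{lemma}

\begin{proof}
By the Johnson bound and (\ref{count}), any partition into $N$ packings is
optimal. Note that $N=(1+o(1))\Lambda$. Put $\sigma=NU_0-\binom nk$, so that
$0\le\sigma<U_0$. Let $Z$ be the multigraph with $\sigma$ edges given by Lemma
\ref{balanced}, and let $\A=K^k+Z$. The point degrees of $\A$ differ by at most
one and have mean $kNU_0/n\le NU_1$, so none exceeds $NU_1$. Lemma \ref{leaves3}
gives $N$ small leaves that fit $K^k$, and Construction \ref{C1} gives the
partition.

Now let $r_0\ne0$. A $k$-decomposition $\Q$ of the complement of one of these
leaves is a balanced packing with $U_0$ blocks. Give each block of $\Q$ the
weight $1-\sigma/U_0$, round by Theorem \ref{BF}, and then add or remove $O(1)$
blocks of $\Q$. This gives a balanced packing $\Q'\subseteq\Q$ with exactly
$U_0-\sigma$ blocks. The $k$-graph $F=K^k-\Q'$ is balanced and has $(N-1)U_0$
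edges. Its point degrees are $(N-1)(U_1-r_0/n)+O(1)\le(N-1)U_1$. Apply Lemma
\ref{leaves3} to $F$ with $N-1$ colours, and then Construction \ref{C1} with
$Z=0$. This splits $F$ into $N-1$ packings of size $U_0$, and $\Q'$ is the last
packing.
\end{proof}

The hypothesis of Lemma \ref{generic} is a congruence condition on $n$, and it
usually holds.

\begin{lemma}\label{density}
For fixed $t$, the density of the integers $n$ with $r_1\cdots r_{t-1}\ne0$ tends
to $1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Put $\Pi_j=\prod_{l=j}^{t-1}(k-l)$ and $f_j=\Pi_jU_j$. Then $f_t=1$ and
$f_j=(n-j)f_{j+1}-r_j\Pi_{j+1}$, where $r_j\Pi_{j+1}$ is the remainder of
$(n-j)f_{j+1}$ modulo $\Pi_j$. By downward induction, on each residue class
modulo $\Pi_j$ the number $r_j$ is constant and $f_j$ is a monic integer
polynomial in $n$ of degree $t-j$.

Fix $1\le i<t$, and let $q=\ell^a$ be the largest prime power dividing $k-i$. If
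$r_i=0$, then $q$ divides $(n-i)f_{i+1}$. On a class modulo $\Pi_{i+1}$ this is a
monic polynomial of degree $t-i$. An integer at which it vanishes modulo $q$ lies
within $\ell$-adic distance $q^{-1/t}$ of one of its $t-i$ roots in
$\overline{\mathbb Q}_\ell$. Such integers form a union of classes modulo $q$ of
density at most $(t-i)q^{-1/t}$. Restricting to the class modulo $\Pi_{i+1}$
multiplies this bound by at most $\gcd(q,\Pi_{i+1})\le(t-i-1)!$. Hence the
integers with $r_i=0$ have density at most $t!\,q^{-1/t}$. Finally, $q\to\infty$
as $k\to\infty$.
\end{proof}

\begin{lemma}\label{pairs}
Let $t=2$ and $k\ge4$. Put $U=U_0-1$ if $r_1=0<r_0$, and $U=U_0$ otherwise. Then
$K^k$ has an optimal partition into $\lceil\binom nk/U\rceil$ packings.
\end{lemma}

\begin{proof}
If $r_1\ne0$, use Lemma \ref{generic}. If $r_1=r_0=0$, use Theorem \ref{known};
in this case the packings are Steiner systems. Let $r_1=0<r_0$. We recall why
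$D(n,k,2)\le U_0-1$. For a packing with $U_0$ blocks, the graph of uncovered
pairs would have all degrees divisible by $k-1$ and degree sum $(k-1)r_0$. It
would thus have a vertex of degree at least $k-1$ but at most $r_0<k$
non-isolated vertices, which is impossible. Lemma \ref{leaves2} and Construction
\ref{C1} give a partition into $\lceil\binom nk/(U_0-1)\rceil$ packings, and it
is optimal by (\ref{count}).
\end{proof}

Lemmas \ref{johnson}, \ref{generic} and \ref{pairs} together prove our main
theorem.

\begin{theorem}\label{main}
For every $k\ge3$ there is an $n_0(k)$ such that, for $n\ge n_0(k)$,
\[
\chi(n,k,t)=\Big\lceil\binom nk\Big/D(n,k,t)\Big\rceil
\]
in each of the following cases.

{\rm(a)} $t=k-1$. With $m=n-k+1$, the chromatic number of the Johnson graph
$J(n,k)$ is $m$ if $\gcd(m,k!)=1$, is $m+2$ if $m$ is even and $\gcd(m+1,k!)>1$,
and is $m+1$ otherwise.

{\rm(b)} $t=2$ and $k\ge4$. The value is $\lceil\binom nk/(U_0-1)\rceil$ if
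$r_1=0<r_0$, and is $\lceil\binom nk/U_0\rceil$ otherwise.

{\rm(c)} $2\le t\le k-2$ and $r_1\cdots r_{t-1}\ne0$. The value is
$\lceil\binom nk/U_0\rceil$. If also $r_0\ne0$, there is an optimal partition in
which all packings, with at most one exception, attain the Johnson bound.
\end{theorem}

\begin{thebibliography}{99}
\small

\bibitem{BJ} J. Bao and L. Ji, The completion of optimal $(3,4)$-packings,
arXiv:1401.2022.

\bibitem{Baranyai} Zs. Baranyai, On the factorization of the complete uniform
hypergraph, in {\it Infinite and Finite Sets}, Vol. I, North-Holland, 1975,
91--108.

\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, {\it Discrete
Appl. Math.} 3 (1981), 1--8.

\bibitem{BE} A. E. Brouwer and T. Etzion, Some new distance-4 constant weight
codes, {\it Adv. Math. Commun.} 5 (2011), 417--424.

\bibitem{BSSS} A. E. Brouwer, J. B. Shearer, N. J. A. Sloane and W. D. Smith, A
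new table of constant weight codes, {\it IEEE Trans. Inform. Theory} 36 (1990),
1334--1380.

\bibitem{CY} Y. Caro and R. Yuster, Packing graphs: the packing problem solved,
{\it Electron. J. Combin.} 4 (1997), R1.

\bibitem{Etzion} T. Etzion, Optimal partitions for triples; Partitions of triples
into optimal packings, {\it J. Combin. Theory Ser. A} 59 (1992), 161--176 and
269--284.

\bibitem{EB} T. Etzion and S. Bitan, On the chromatic number, colorings, and
codes of the Johnson graph, {\it Discrete Appl. Math.} 70 (1996), 163--175.

\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs
via iterative absorption: hypergraph $F$-designs for arbitrary $F$, {\it Mem.
Amer. Math. Soc.} 284 (2023); arXiv:1611.06827.

\bibitem{GM} C. Godsil and K. Meagher, {\it Erd\H{o}s--Ko--Rado Theorems:
Algebraic Approaches}, Cambridge University Press, 2016.

\bibitem{GS} R. L. Graham and N. J. A. Sloane, Lower bounds for constant weight
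codes, {\it IEEE Trans. Inform. Theory} 26 (1980), 37--43.

\bibitem{JPF} R. Javadi, E. Poorhadi and F. Fallah, On the packing for triples,
arXiv:1905.10807.

\bibitem{Ji} L. Ji, Partition of triples of order $6k+5$ into $6k+3$ optimal
packings and one packing of size $8k+4$, {\it Graphs Combin.} 22 (2006),
251--260.

\bibitem{Johnson} S. M. Johnson, A new upper bound for error-correcting codes,
{\it IRE Trans. Inform. Theory} 8 (1962), 203--207.

\bibitem{K1} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{K2} P. Keevash, The existence of designs II, arXiv:1802.05900.

\bibitem{K3} P. Keevash, Coloured and directed designs, in {\it Building Bridges
II}, Springer, 2019; numbering as in arXiv:1807.05770.

\bibitem{Lu} J. X. Lu, On large sets of disjoint Steiner triple systems I--VI,
{\it J. Combin. Theory Ser. A} 34 (1983), 140--182, and 37 (1984), 136--192.

\bibitem{PS} N. Pippenger and J. Spencer, Asymptotic behavior of the chromatic
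index for hypergraphs, {\it J. Combin. Theory Ser. A} 51 (1989), 24--42.

\bibitem{Teirlinck} L. Teirlinck, A completion of Lu's determination of the
spectrum for large sets of disjoint Steiner triple systems, {\it J. Combin.
Theory Ser. A} 57 (1991), 302--305.

\end{thebibliography}
\end{document}
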